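\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\B}{\mathcal B}
\newcommand{\Hh}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{The Energy Threshold in the Sommerfeld Paradox}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 76, 35}

\begin{abstract}
The Couette linear shear is linearly stable at every Reynolds number $R$, yet the perturbations needed to destroy it shrink as $R$ grows. Trefethen, Trefethen, Reddy and Driscoll conjectured in 1993 that the critical amplitude is $R^{-\gamma}$ with $\gamma>1$. In the $H^2$ norm the exponent is now known to be $1$. We show that in the kinetic energy norm it is strictly larger. For the 3D Navier-Stokes equations on $\mathbb T\times\mathbb R\times\mathbb T$, we construct oscillatory perturbations of $L^2$ norm $R^{-7/6}$, up to a power of $\log R$, which grow to a size independent of $R$. They carry the flow to a 3D shear that is linearly unstable under the Euler dynamics. The growth comes from a parametric resonance of Kelvin waves. Conversely, again up to logarithms, every perturbation of $L^2$ norm $R^{-5/4}$ stays small, and so does every perturbation of size $R^{-7/6}$ with one horizontal derivative in $L^2$. Thus the energy exponent lies between $7/6$ and $5/4$, and it equals $7/6$ for horizontally regular perturbations.
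\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In 1887 Kelvin \cite{Kel} suggested that a laminar flow may be stable for every viscosity, and that its unsteadiness in practice reflects limits of stability which narrow as the viscosity decreases. The linear shear $(y,0,0)$ became the test case. Sommerfeld \cite{Som} found no growing mode, and Romanov \cite{Rom} proved that there is none, while experiments produce turbulence. This conflict is the Sommerfeld paradox.

Trefethen, Trefethen, Reddy and Driscoll \cite{TTRD} made the paradox quantitative. They asked for the exponent $\gamma$ in the critical amplitude $R^{-\gamma}$, and conjectured that $\gamma>1$. The value $1$ is the limit of linear theory. The lift-up effect \cite{EP} turns a streamwise roll of size $1/R$ into a streak of size one, and no linear mechanism does better. So the conjecture says that the nonlinearity adds a power of $R$ to the best linear amplification.

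The evidence has been divided. Most low-dimensional models give $\gamma>1$ \cite{BT}, but Waleffe \cite{Wal} objected that they misrepresent the nonlinearity. Simulations gave $5/4$ for oblique waves \cite{LHR}, and about $1.35$ for optimized perturbations of least energy \cite{DMBH}. Chapman's asymptotic analysis \cite{Cha} gave $\gamma=1$. On the rigorous side, after the bound $21/4$ of \cite{KLH}, Bedrossian, Germain and Masmoudi proved $\gamma\le1$ in Gevrey classes \cite{BGM1} and $\gamma\le3/2$ in high Sobolev spaces \cite{BGM2}. Wei and Zhang \cite{WZ} proved $\gamma\le1$ in $H^2$, and Chen, Wei and Zhang \cite{CWZ} extended this to a channel with walls. These theorems exclude the conjectured gain for perturbations with small derivatives. For the energy norm, \cite{WZ} and parabolic smoothing give only $1\le\gamma\le2$.

Li and Lin \cite{LL} argued that the choice of norm is at the heart of the paradox. They exhibited oscillatory shears which are close to the linear shear in energy, though not in vorticity, and are linearly unstable. In two dimensions, the influence of regularity was developed further in \cite{LZ,DM,LMZ}. We follow this point of view in three dimensions and prove
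\begin{equation}\label{main}
\tfrac76\le\gamma(L^2)\le\tfrac54,\qquad
\gamma(H^s_{x,z}L^2_y)=\tfrac76\quad(s\ge1).
\end{equation}
The lower bounds are Theorem \ref{growth} and the upper bounds are Theorem \ref{stable}. Theorem \ref{unstable} shows that the state reached from our perturbations is linearly unstable.

The main idea is to spend the initial energy on a wave that changes the stability of the flow, and to let a second wave draw its energy from the shear. The first wave is two-dimensional and oscillates in $y$ at frequencies near $R^{1/3}$. The Orr mechanism \cite{Orr} turns it into a vertical velocity of size about $1/R$, lasting for a time of about $R^{1/3}$. This costs only $R^{-7/6}$ in $L^2$. During that time, a pair of oblique waves with twice the streamwise wavelength obeys
\begin{equation}\label{volt0}
Z(t)=z_0+\frac{\lambda^3}{2}\int^t(t-t')^2Z(t')\,dt',\qquad \lambda\approx R^{-1/3},
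\end{equation}
and grows exponentially. A logarithmic increase in the first wave amplifies the pair by a power of $R$. The pair then drives a roll of size $1/R$, which lifts up a streak of size one.

Several ingredients are classical. The subharmonic resonance goes back to Craik \cite{Cra}, and kernels like that of \eqref{volt0} arise in the formal critical layer theories of Goldstein and Lee \cite{GL} and Wu \cite{Wu}. Those works concern flows that already carry nearly neutral modes. The generation of rolls by oblique waves is the scenario of \cite{SH,Cha}. Shrinking radii of analyticity are used to control echoes in \cite{BM}. Our treatment of streaks uses the straightened coordinates of \cite{BGM1,BGM2} and the good unknown of \cite{WZ}.

Three points about the scope of the results should be made clear.
\begin{enumerate}
\item As in \cite{BGM1,BGM2,WZ}, we work on $\mathbb T\times\mathbb R\times\mathbb T$. We do not treat walls.
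\item The exponent refers to a departure from the linear shear of a size independent of $R$; see Section 2. We prove that the flow arrives at a linearly unstable shear, which is the criterion for the onset of transition used in \cite{LL}. We do not follow this secondary instability, and we make no claim about sustained turbulence.
\item The exact value of $\gamma(L^2)$ in $[7/6,5/4]$ remains open. If it exceeds $7/6$, the responsible perturbations must be horizontally rough.
\end{enumerate}

Section 2 sets up the problem. Section 3 proves the nonlinear growth, Section 4 the linear instability of the resulting shear, and Section 5 the stability below the threshold. The Appendix proves a lemma on streaks that is used for both bounds.

\section{Mathematical Formulation}

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\nu=1/R$. The perturbation $u=(u^1,u^2,u^3)$ of the linear shear solves
\begin{equation}\label{NS}
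\partial_tu+y\partial_xu+u^2e_1+\nabla P-\nu\Delta u=f,\qquad\nabla\cdot u=0,
\end{equation}
on $\mathbb T\times\mathbb R\times\mathbb T$, with $f=-u\cdot\nabla u$. Solutions are Leray-Hopf solutions, satisfying the energy inequality from time $0$ and from almost every later time. For a norm $X$, the \emph{threshold exponent} $\gamma(X)$ is the infimum of those $\gamma$ for which
\[
\sup\big\{\|u(t)\|_{L^2}:\ t\ge0,\ \|u(0)\|_X\le R^{-\gamma}\big\}\longrightarrow0\qquad(R\to\infty).
\]
By \cite{WZ} and the lift-up effect, $\gamma(H^2)=1$.

Throughout, $R$ is large and
\[
L=\log R,\qquad T=R^{1/3},\qquad t_1=TL^2 .
\]
We write $a\lesssim b$ for $a\le Cb$, and $a\la b$ for $a\le L^Cb$, with $C$ absolute. The $x$-average of $u$ is $\bar u$. We put $u_{\neq}=u-\bar u$ and $u^\perp=(u^2,u^3)$. Let $\B(u,v)$ be the solution of the linear system \eqref{NS} with zero data and $f=-u\cdot\nabla v$.

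Write $u=\sum_{\alpha,\beta}\int\hat u(p)e^{i(\alpha x+\eta y+\beta z)}d\eta$, where $p=(\alpha,\eta,\beta)$. Put $k=\max(1,|(\alpha,\beta)|)$ and $K=(k^2+\eta^2)^{1/2}$. We often omit hats. A Kelvin mode moves along $\eta=\xi-\alpha t$, and we call $\xi$ its label. For $\alpha\ne0$, its critical time is $\xi/\alpha$. Define
\[
\zeta[f]=k^2f^2-\eta(\alpha f^1+\beta f^3),\qquad\omega[f]=\beta f^1-\alpha f^3 .
\]
For $(\alpha,\beta)\neq0$ and fixed $\xi$, the system \eqref{NS} is equivalent to
\begin{gather}
\Big(\frac d{dt}+\nu K^2\Big)\zeta=\zeta[f],\qquad
\Big(\frac d{dt}+\nu K^2\Big)\omega=-\beta u^2+\omega[f],\label{kelvin}\\
u^2=\frac{\zeta}{K^2},\qquad u^1=\frac{\beta\omega-\alpha\eta u^2}{k^2},\qquad
u^3=-\frac{\alpha\omega+\beta\eta u^2}{k^2},\label{recon}
\end{gather}
where $\zeta=\zeta[u]$ and $\omega=\omega[u]$. For $\alpha=\beta=0$ we have $u^2=0$, and $u^1,u^3$ solve heat equations. The propagator from $t'$ to $t$ is the inviscid one times $\exp(-\nu\int_{t'}^t|p|^2)$, and
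\begin{equation}\label{enh}
\nu\int_{t'}^t|p|^2\ge\frac{\nu\alpha^2(t-t')^3}{12}.
\end{equation}

After time $t_1$ our solutions will be almost independent of $x$. To describe them, let $h=h(t)=\min(1,\sqrt{\nu t})$, and for functions of $(y,z)$ put
\[
\|g\|_h=h^{-1/2}\|(1-h^2\Delta)^{20}g\|_{L^2},\qquad\|g\|_h'=\|g\|_h+\|\partial_zg\|_h .
\]

\begin{lemma}\label{streak}
There is $\ve_0>0$ such that the following holds for $\ve\le\ve_0$ and large $R$. Suppose $u(t_1)\in H^\infty$, $\|u_{\neq}(t_1)\|_{H^2}\le e^{-L^2/4}$, $\|\bar u^1(t_1)\|_{L^2}\le\ve$, and, for $t_1\le t\le R$,
\begin{equation}\label{hyp}
\|e^{\nu(t-t_1)\Delta}\bar u^\perp(t_1)\|_h'\le\ve\nu/h,\qquad
\|e^{\nu(t-t_1)\Delta}\nabla\bar u^1(t_1)\|_h\le\ve h .
\end{equation}
Let $s$ and $s_{\rm lin}$ be the $x$-independent solutions of the nonlinear and the linearized equations with datum $\bar u(t_1)$. Then $u$ is global and smooth, $\|u(t)\|_{L^\infty}\to0$, and for all $t\ge t_1$,
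\[
\|u-s\|_{H^2}\le\nu^{10},\qquad\|s\|_{L^2}\lesssim\|\bar u^1(t_1)\|_{L^2}+R\|\bar u^\perp(t_1)\|_{L^2}.
\]
For $t_1\le t\le R$,
\begin{equation}\label{S}
\|s^\perp\|_h'\lesssim\ve\nu/h,\qquad\|\nabla s^1\|_h\lesssim\ve h,\qquad\|s^1\|_{L^2}\lesssim\ve,
\end{equation}
and $s-s_{\rm lin}$ satisfies \eqref{S} with $\ve^2$ in place of $\ve$.
\end{lemma}

The proof is in the Appendix. The lemma does not follow from \cite{WZ}, because the rolls it allows are far larger than $\nu$ in $H^2$.

\section{Nonlinear Growth of the Oscillatory Perturbations}

Define
\[
\Sigma(\sigma)=-2\pi\sigma\,e^{\sigma\Delta}\big(\sgn(y)e^{-2|y|}\cos2z\big).
\]

\begin{theorem}\label{growth}
There is $C>0$ such that, for every small $\ve>0$ and all $R\ge R(\ve)$, there is a real divergence-free $u_0$ with the following properties. Its Fourier transform is supported in $(\alpha,\beta)\in\{(\pm2,0),(\pm1,\pm1)\}$, $|\eta|\le R^{1/3}$. The solution with datum $u_0$ is global and smooth, and
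\[
\|u_0\|_{L^2}\le R^{-7/6}(\log R)^C,\qquad
\|u(R)-\ve\Sigma(1)e_1\|_{H^2}\le C\ve^2 .
\]
\end{theorem}

In particular, $u(R)$ is bounded below in $L^2$ and in $L^\infty$ independently of $R$. This gives the lower bounds in \eqref{main}. It also gives $\gamma(H^s)\ge\frac76-\frac s3>1$ for $0\le s<\frac12$.

The proof has three steps: a bilinear estimate, the solution of the resonant linear problem, and the computation of the roll. Let $M=L^{C_0}$, where $C_0$ is fixed at the end. The exponents hidden in $\la$ will not depend on $C_0$. Put
\[
\tau=T/M^8,\qquad\lambda=\tau^{-1}\log T,\qquad\rho^2=\tau/M^{14},\qquad
\ell=k+|\xi|/\tau,\qquad t_*=\tau+t .
\]
We work on two time intervals. On the first, $[0,4\tau]$, we set $S=4\tau$ and $\mu=3$. On the second, $[4\tau,t_1]$, we set $S=t_1$ and $\mu=2$.

For $\alpha\ne0$ let $\eta_\pm=\max(\pm\eta\sgn\alpha,0)$, and define
\[
m=1+\frac{\min(\eta_+,\tau)}k,\qquad
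b=\max\Big\{1,\Big(\frac{|\alpha|}k+\frac{k+\eta_-}S\Big)^{-1}\Big\},\qquad n=mb .
\]
Here $m$ accounts for future Orr amplification, and $b$ for lift-up. Both are nondecreasing in $\eta\sgn\alpha$. Also $b\le k/|\alpha|$ and $n\lesssim\tau$. For $\alpha=0$ let $m=\min(K,S)$ and $n=S$. Put
\[
|f|_*=m|f^1|+n(|f^2|+|f^3|).
\]
We have $|\eta|\le\ell t_*$ and $|\alpha|t_*\le\ell(\tau+K)$. So if $p\cdot u=0$ and $|u|_*\le1$, then
\begin{equation}\label{vert}
|u^2|\lesssim\frac k{Kn}\lesssim\frac1m\Big(\frac{|\alpha|}K+\frac kS\Big)\lesssim\frac{\ell}{mt_*}\Big(1+\frac\tau K\Big).
\end{equation}
Our norm is $\|u\|=\sup_{t,p}\Phi|\hat u|_*$, where
\[
\Phi=S\tau\,\rho_\alpha\,\phi_\alpha(t)\,\ell^{20}\exp\big[(\mu-L^{-1}\log(t_*/\tau))\ell\big].
\]
Here $\rho_0=\tau/S$, and $\rho_\alpha=\rho^{|\alpha|}$ for $\alpha\neq0$. On the first interval, $\phi_\alpha=1$ for even $\alpha$. For odd $\alpha$, it equals $T$ on $[0,\tau]$, $e^{\lambda(2\tau-t)}$ on $[\tau,2\tau]$, and $1$ afterwards. On the second interval, $\phi_0=1$ and $\phi_\alpha=e^{t/T}$ for $\alpha\ne0$. In both cases $\phi_{\alpha_1+\alpha_2}\le\phi_{\alpha_1}\phi_{\alpha_2}$.

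\begin{lemma}\label{bil}
On either interval the following hold.

(i) For each label, a solution of the linear system \eqref{NS} satisfies
\[
\sup_t\Phi|u|_*\la(\Phi|u|_*)_{\rm initial}+
\min\Big\{\sup_t\frac{t_*}\ell\Phi|f|_*,\ \int\Phi|f|_*\,dt\Big\}.
\]

(ii) For divergence-free $u,v$ we have $\|\B(u,v)\|\la\Gamma\|u\|\|v\|$. Here $\Gamma=S/\tau$ for the interactions with $\alpha_1\alpha_2\ge0$. For those with $\alpha_1\alpha_2<0$ and $\min(|\alpha_1|,|\alpha_2|)\ge j$, one can take $\Gamma=\tau\rho^{-2j}$.
\end{lemma}

\begin{proof}
(i) Let $\sigma=\int_{t'}^t\ell/t_*$. Apply the inviscid propagator to a force with $|f|_*\le1$ at time $t'$. Primes denote values at $t'$. We claim that $|u(t)|_*\lesssim L(1+\sigma)^2$. For $\alpha=0$ this follows from $|u^2|\lesssim k/(KS)$ and $\dot u^1=-u^2$.

Let $\alpha\neq0$. While $\eta_+>0$ we have $\ell/t_*\ge|\alpha|/\tau$. Hence $\eta_+'-\eta_+\le\tau\sigma$, and so $mK'/(m'K)\lesssim1+\sigma$. Since $b\le b'$ and $|\zeta[f]|\lesssim kK'/n'$, we get
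\[
|u^2|\lesssim(1+\sigma)\frac{k}{Kn}.
\]
The weight $m$ does not increase in time, and $\int|\alpha|/K\,dt\lesssim L+\sigma$. Thus \eqref{kelvin} and \eqref{vert} give $m|\omega|/k\lesssim L(1+\sigma)^2$. The claim follows from \eqref{recon} and $b\le k/|\alpha|$. By \eqref{enh}, $\Phi(t)/\Phi(t')$ times the viscous factor is $O(e^{-\sigma/L})$. Duhamel's formula now gives (i).

(ii) Let $p=p_1+p_2$, $p_j\cdot u_j=0$ and $|u_j|_*\le1$. Let $\ell_+$ and $\ell_-$ be the larger and the smaller of $\ell_1,\ell_2$. We claim that
\begin{equation}\label{point}
|(u_1\cdot p_2)u_2|_*\lesssim\ell_-^{10}\Big(1+\frac\tau{K_1}\Big)\frac{S\ell_+}{t_*}\times
\begin{cases}1,&\alpha_1\alpha_2\ge0,\\ n,&\alpha_1\alpha_2<0.\end{cases}
\end{equation}
In proving this we suppress powers of $\ell_-$, never more than ten in all, and one factor $1+\tau/K_1$. Recall that $S/t_*\gtrsim1$. By \eqref{vert}, $|u_1\cdot p_2|\lesssim\ell_+/m_1$. This settles the case $\alpha_1\alpha_2<0$.

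By symmetry, let $\alpha_1,\alpha_2\ge0$. Then $m\lesssim m_1m_2$, which handles the first component. It remains to bound $|u_1\cdot p_2|\,n/n_2$. If $\alpha_2=0$, then $n\lesssim n_2$. So let $\alpha_2>0$.

Suppose first that $\ell_1\le\ell_2$. Then $(\alpha,k)$ is comparable to $(\alpha_2,k_2)$. If $\eta_1\le0$, monotonicity gives $n\lesssim n_2$. If $\eta_1>0$, then $\eta_1\le\ell_1\tau$, so $m_1\gtrsim1+\eta_1$. Increasing $\eta$ by $\eta_1$ multiplies $m$ by at most $1+\eta_1/k$, and $b$ by at most $\min(k,1+\eta_1/k)$. Hence $n\lesssim m_1n_2$, which suffices.

Suppose next that $\ell_1>\ell_2$. The horizontal part of $u_1\cdot p_2$ contributes at most $n/(m_1m_2)\lesssim b\lesssim\ell_1$. For the remaining term $|u_1^2\eta_2|\,n/n_2$ there are three cases.
\begin{itemize}
\item If $\eta\le-|\eta_2|/2$, then $m=1$ and $b|\eta_2|\lesssim S$. Use the last bound in \eqref{vert}.
\item If $\eta_2>0$, then $\eta_2\lesssim n_2$ and $n\lesssim\tau$. Use the same bound.
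\item Otherwise $\eta_1>|\eta_2|/2$ and $\eta\le\eta_1$. Then $|u_1^2\eta_2|\lesssim k_1/n_1$ and $n\lesssim n_1$.
\end{itemize}
This proves \eqref{point}.

Finally, $\ell\le\ell_1+\ell_2$ and $\ell_+\ell^{20}(\ell_1\ell_2)^{-20}\lesssim\ell\,\ell_-^{-20}$. Also
\[
\sum_{\alpha_1,\beta_1}\int\ell_-^{-10}(1+\tau/K_1)\,d\xi_1\lesssim\tau L .
\]
Part (ii) follows from (i) on inserting the weights $\rho_\alpha$. For opposite signs, we use that $n\rho_\alpha\lesssim\tau\rho^{|\alpha|}$ for every $\alpha$, including $\alpha=0$.
\end{proof}

We now define the datum. It has $\omega=0$, and $\zeta$ vanishes unless $\xi/\alpha\in[\tau,2\tau]$. There we set
\begin{equation}\label{data}
\zeta=\pm i\,\frac{8\sqrt2}{\pi^2}\lambda^3\ \text{ at }(\alpha,\beta)=(\pm2,0),\qquad
\zeta=z_0\ \text{ at }(\alpha,\beta)=(\pm1,\pm1).
\end{equation}
The number $z_0>0$ is fixed below, and is comparable to $(\ve\lambda)^{1/2}T^{-3}$. By \eqref{recon},
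\[
\|u_0\|_{L^2}\lesssim(\lambda^3+z_0)\tau^{-1/2}\lesssim L^3M^{28}R^{-7/6}.
\]
Only frequencies with $\alpha+\beta$ even will occur.

Let $V$ and $g$ be the linear solutions generated by the two parts of \eqref{data}. On the first interval,
\begin{equation}\label{sizes}
\|V\|\la\tau^2\rho^2\lambda^3\la M^{-14},\qquad\|g\|\la\tau^2\rho\,Tz_0\la M^{-23}.
\end{equation}
Let $\Hh u$ be the part of $\B(V,u)+\B(u,V)$ in which the modes $\alpha=\pm2$ of $V$ meet the modes $\alpha=\mp1$ of $u$. This is the resonant interaction, and it is the only one that is not small.

Let $z$ be a function of the critical time $t_c=\xi/\alpha\geq0$, which may also depend on $\alpha=\pm1$ and $\beta$. Denote by $q[z]$ the divergence-free field with
\[
u^2=0,\qquad\omega=-\frac{\pi\beta}k\,z(t_c)\,\mathbf 1_{t>t_c}.
\]
Define
\[
(\mathcal Kz)(t_c)=\frac{\lambda^3}2\int_0^{t_c}(t_c-t')^2\,\mathbf 1_{2\tau\le t_c+t'\le4\tau}\,z(t')\,dt',
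\]
and let $Z$ solve $Z=z_0\mathbf 1_{[\tau,2\tau]}+\mathcal KZ$. It is nonnegative and supported in $[\tau,3\tau]$. On $[\tau,2\tau]$ it equals $z_0\sum_j(\lambda(t_c-\tau))^{3j}/(3j)!$. Beyond $2\tau$, both $Z$ and $Z'/\lambda$ are $O(z_0Te^{-\lambda(t_c-2\tau)/2})$. Hence
\begin{equation}\label{Z}
\|Z\|_{L^2}^2\asymp(z_0T)^2/\lambda,\qquad\|Z\|_{BV}\lesssim z_0T .
\end{equation}

\begin{lemma}\label{res}
On the first interval, $\|(I-\Hh)^{-1}\|\la1$. Moreover $D=(I-\Hh)^{-1}g$ satisfies $\Phi|D-q[Z]|_*\la M^{-24}\|g\|$ at $t=4\tau$.
\end{lemma}

\begin{proof}
The operator $\Hh$ preserves $\beta$, so fix an odd $\beta$. Put $E=1/\Phi$, which is nondecreasing in $t$, and $\ell_0=1+|\xi|/\tau$. Let $u=G+w$ with $w=\Hh u$.

The field $V$ has no third component and does not depend on $z$. It is supported in $|\xi|\le4\tau$, and $\int|\hat V|d\xi\la\tau^{-3}$. So the force $f$ that generates $w$ obeys
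\begin{equation}\label{force}
|f|\la\ell_0\tau^{-2}E\sup\big(|u|/E\big),
\end{equation}
where the supremum is over labels within $4\tau$ of $\xi$. Since $n\lesssim\tau$, Lemma \ref{bil}(i) gives
\begin{equation}\label{H1}
\|\Hh u\|\la\sup\frac{\ell_0|u|}{\ell E}.
\end{equation}
For $|\xi|\ge10\tau$, the values of $K$ along the path are comparable and exceed $\tau$. There the inviscid propagator has Euclidean norm $O(1+\sigma)$, and \eqref{force} gives $|w|\la\tau^{-1}E\|u\|$. For $|\xi|\le10\tau$ we have $\ell_0/\ell\lesssim1/k$. Therefore
\[
\|w\|\la\|G\|+\tau^{-1}\|u\|+k^{-1}\|w\|.
\]
This gives $\|u\|\la\|G\|$ once $k$ exceeds a fixed power of $L$.

Now let $k\la1$. For $|\xi|\le10\tau$, \eqref{force} gives $|\omega[f]|\la\tau^{-2}E\|u\|$ and $|\zeta[f]|\la\tau^{-1}E\|u\|$. The viscous factor is $1+O(L^CM^{-24})$, because $\nu\tau^3=M^{-24}$. Let $z(t_c)$ be the value of $\zeta[w]$ at the critical time, for $0\le t_c\le4\tau$. Integrating \eqref{kelvin} and using $\int_{\mathbb R}K^{-2}dt=\pi/k$, we obtain, for all labels,
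\begin{equation}\label{struct}
|w-q[z]|\la(K^{-1}+M^{-24})E\|u\|.
\end{equation}

Next apply $\Hh$ to $w-q[z]$. The term $M^{-24}$ is handled by \eqref{H1}. So is the term $K^{-1}$ for $|\xi|\ge10\tau$. For the other labels we use the time-integral bound in Lemma \ref{bil}(i), together with $|\hat V|\lesssim\lambda^3/K_1$ and $\iint(K_1K_2)^{-1}d\xi_1dt\lesssim L^2$. This gains a factor $\tau^{-1}$. Thus
\begin{equation}\label{H2}
\|\Hh(w-q[z])\|\la M^{-24}\|u\|.
\end{equation}

It remains to compute $\Hh q[z]$. Take $p_1=(2,\eta_1,0)$ and $p_2=(-1,\eta_2,\beta)$. For $q=q[z]$ we have $q^2=0$ and $\beta q^3=q^1$. A direct calculation gives
\[
\zeta\big[-i(V\cdot p_2)q-i(q\cdot p_1)V\big]=2i(\eta\eta_2-k^2)V^2q^1,\qquad
q^1=-\frac{\pi\beta^2}{k^3}z(t').
\]
Here $t'$ is the critical time of $p_2$. If $t_c$ is that of $p$, then $\eta=t_c-t$, $\eta_2=t-t'$ and $\xi_1=t_c+t'$. Moreover,
\[
\int_{t'}^{t_c}\frac{(t_c-t)(t-t')-k^2}{4+(t_c+t'-2t)^2}\,dt=\frac\pi{16}(t_c-t')^2+O(k^2\tau).
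\]
The interaction with the opposite signs is the mirror image of this one. Inserting \eqref{data}, we find
\begin{equation}\label{volt}
z_{\alpha}=\frac{2\sqrt2\,\beta^2}{k^3}\,\mathcal Kz_{-\alpha}+r_\alpha,\qquad
|r_\alpha|\la\big(\|G\|+M^{-24}\|u\|\big)E(t_c).
\end{equation}
The coefficient equals $1$ for $\beta=\pm1$, and is smaller for the other odd $\beta$.

The operator $\mathcal K$ vanishes for $t_c\le\tau$, and it involves only $t'\le2\tau$. On $[\tau,2\tau]$, the kernel $\frac12\lambda^3t^2$ has a resolvent kernel bounded by $\lambda e^{\lambda t}$. This growth matches that of $1/\phi_1$, and $\lambda\tau\le L$. Hence \eqref{volt} gives $|z|\la(\|G\|+M^{-24}\|u\|)E$. By \eqref{H1} and \eqref{H2},
\[
\|w\|\la\|G\|+M^{-24}\|u\|,
\]
so $\|u\|\la\|G\|$. The same estimate holds for $\theta\Hh$ with $0\le\theta\le1$. The method of continuity then shows that $I-\Hh$ is invertible.

For $G=g$, the field $g$ itself satisfies \eqref{struct}, with $z=z_0\mathbf 1_{[\tau,2\tau]}$. So we may repeat the argument with $D$ in place of $w$. The critical values of $\zeta[D]$ solve the equation for $Z$ up to an error $\la M^{-24}\|g\|E$. It follows that
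\[
|D-q[Z]|\la(K^{-1}+M^{-24})E\|g\|,\qquad\|D-g-\Hh q[Z]\|\la M^{-24}\|g\|.
\]
At $t=4\tau$, use the first bound for $t_c\le3\tau$, where $K\ge\tau$ and $n\lesssim1$. Use the second for $t_c>3\tau$, where $g$, $q[Z]$ and $\Hh q[Z]$ all vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
On the first interval write $u=V+D+r$. The equation becomes
\[
(I-\Hh)r=\B(V,V)+\mathcal N(D+r)+\B(D+r,D+r),
\]
where $\mathcal N=\B(V,\cdot)+\B(\cdot,V)-\Hh$. In $\B(V,V)$ and in $\mathcal N$, either $\alpha_1\alpha_2\ge0$ or $j\ge2$, and $\tau\rho^{-4}\le1$. So Lemma \ref{bil} and \eqref{sizes} give
\[
\|\B(V,V)\|\la M^{-28},\qquad\|\mathcal N\|\la M^{-14}.
\]
In general $\|\B\|\la\tau\rho^{-2}=M^{14}$, while $\|D\|\la M^{-23}$. For $C_0$ large, the contraction principle gives a solution with $\|r\|\la M^{-28}$.

At $t=4\tau$ all modes of $V$ have $\eta_-\ge4\tau$. Hence $\Phi|V|_*\la\tau^{-1}$ there. Passing to the norm of the second interval costs a factor $\la M^8$. Indeed, $S$ grows by this factor. For $\alpha\neq0$, the change in $b$ is at most $k$, which is absorbed by the decrease of $\mu$. For $\alpha=0$, the products $\rho_0m$ and $\rho_0n$ do not increase.

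Let $q$ now be the linear solution on the second interval with datum $q[Z](4\tau)$. Then $\|q\|\la M^{-15}$. The datum $u(4\tau)$ differs from that of $q$ by $\la M^{-20}$, and still $\|\B\|\la M^{14}$. A second contraction gives
\begin{equation}\label{expand}
\|u-q\|\la M^{-16},\qquad\|u-q-\B(q,q)\|\la M^{-17}.
\end{equation}
In particular $\|u_{\neq}(t_1)\|_{H^2}\le e^{-L^2/4}$, because of the weight $e^{t/T}$.

We compute the roll. We have $q^2=0$ and $q^3=\Theta(t,x,y)\sin z$. The transform of $\Theta$ is $i\pi\alpha Z(\xi/\alpha)/\sqrt2$ times the viscous factor. So the $(y,z)$ part of $-\overline{q\cdot\nabla q}$ is $-\overline{\Theta^2}\sin2z\,e_3$. Since $\tau=o(T)$, the transform of $\int_{4\tau}^{t_1}\overline{\Theta^2}\,dt$ is
\[
(\kappa_0+o(1))\,T\int Z(\xi)Z(\xi-\eta)\,d\xi,\qquad\kappa_0=\pi^2\int_0^\infty e^{-2\sigma^3/3}d\sigma,
\]
uniformly in $\eta$. We fix $z_0$ by $\kappa_0T\|Z\|_{L^2}^2=\ve\nu$. By \eqref{Z}, it has the size stated after \eqref{data}.

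Let $\chi(\eta)$ be the autocorrelation of $Z$ divided by $\|Z\|^2_{L^2}$. It satisfies $0\le\chi\le1$ and is supported in $|\eta|\le2\tau$. By \eqref{Z}, it tends to $1$ locally uniformly. The heat flow is negligible on its support, because $\nu\tau^2t_1=o(1)$. On the modes $\alpha=0$, the weights of $u^\perp$ and $u^1$ are at least $t_1\tau^2e^\ell$ and $\tau^2\min(K,t_1)e^\ell$. So \eqref{expand} yields, at time $t_1$,
\begin{equation}\label{roll}
\widehat{\bar u^\perp}=-\ve\nu\,\chi(\eta)\,\hat W+o(\nu)e^{-\ell},\qquad
K|\widehat{\bar u^1}|\la T^{-2}e^{-\ell/2}.
\end{equation}
Here $W$ is the Leray projection of $2\pi\delta_0(y)\sin2z\,e_3$. Its vertical component is $-2\pi\sgn(y)e^{-2|y|}\cos2z$.

Since $T^{-1}\le h(t_1)\le\tau^{-1}$, the first formula in \eqref{roll} gives the first bound in \eqref{hyp}, with $C\ve$ in place of $\ve$. The second formula bounds the left side of the second inequality in \eqref{hyp} by $L^Ch^{-1/2}T^{-2}\tau^{1/2}\le L^CM^{-4}h$. It also gives $\|\bar u^1(t_1)\|_{H^1}=o(1)$. So Lemma \ref{streak} applies. Finally,
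\[
s_{\rm lin}^1(t)=e^{\nu(t-t_1)\Delta}\big(\bar u^1(t_1)-(t-t_1)\bar u^2(t_1)\big).
\]
By \eqref{roll} and dominated convergence,
\begin{equation}\label{limit}
s^1_{\rm lin}(\sigma R)\longrightarrow\ve\Sigma(\sigma)\quad\text{in }H^3,\qquad0<\sigma\le1 .
\end{equation}
The theorem follows from Lemma \ref{streak}.
\end{proof}

\section{Inviscid Linear Instability of the Resulting 3D Shear}

If $u$ solves \eqref{NS} at Reynolds number $R$, then $N^{-1}u(t,Nx,Ny,Nz)$ solves it at Reynolds number $N^2R$, on the same domain for integer $N$. This rescaling changes the sizes in Theorem \ref{growth} only by constants.

\begin{theorem}\label{unstable}
There are an integer $N$ and numbers $\ve,\sigma_*>0$ such that the following holds for all large $R$. Rescale the solution of Theorem \ref{growth} by $N$. At time $R$, its total velocity is within $O(1/R)$ in $H^2$ of a shear $(U(y,z),0,0)$. The Euler equations linearized at this shear have a mode $e^{i(x-ct)}\mathbf u(y,z)$, with $\mathbf u\in L^2$ and $\operatorname{Im}c\ge\sigma_*$.
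\end{theorem}

\begin{proof}
We work before rescaling, with $U=y+\varphi$, $\varphi=s^1(R)$, and wave number $\alpha=1/N$. The closeness to this shear is part of Lemma \ref{streak}. We have $\varphi=\ve\Sigma(1)+O(\ve^2)$ in $H^3$. Let $\langle\cdot\rangle$ denote the $z$-average, so that $\langle\varphi\rangle=O(\ve^2)$. Let $c$ range over a compact subset of the upper half-plane.

For a mode $e^{i\alpha(x-ct)}$, put $\mathsf w=(a,v,w)=(i\alpha u^1,u^2,u^3)$ and $\Pi=i\alpha P$. The equations are
\begin{equation}\label{mode}
(y-c)a+v+\Pi=f^1,\quad(y-c)(v,w)-\alpha^{-2}\nabla\Pi=f^\perp,\quad a+v_y+w_z=0,
\end{equation}
with $f=\mathcal V\mathsf w=-(\varphi a+v\varphi_y+w\varphi_z,\ \varphi v,\ \varphi w)$. The operator $\mathcal V$ maps $L^2+L^\infty$ to $L^2$ with norm $O(\ve)$.

First solve \eqref{mode} for a given $f\in L^2$. On the modes $\beta\ne0$, formulas \eqref{kelvin} and \eqref{recon} bound the inviscid propagator by $C(1+\alpha t)^2$ in these variables. Its Laplace transform is therefore bounded on $L^2$, uniformly in $\alpha\le1$. On the mode $\beta=0$ we have $a=-v'$, $w=f^3/(y-c)$, and
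\[
(\alpha^2-\partial_y^2)v=\Big(\frac{f^1}{y-c}\Big)'+\frac{f^1}{(y-c)^2}+\frac{\alpha^2f^2}{y-c}.
\]
Since $|e^{-\alpha|y-y'|}-e^{-\alpha|y|}|\le\alpha|y'|$, we obtain
\[
\mathsf w=\frac{J(f)}{2\alpha}\,\mathsf e+\mathcal Rf,\qquad
J(f)=\int\frac{\langle f^1\rangle}{(y-c)^2}\,dy,\qquad
\mathsf e=(\alpha\sgn y,1,0)e^{-\alpha|y|}.
\]
Here $\mathcal R:L^2\to L^2+L^\infty$ is analytic in $c$ and bounded uniformly in $\alpha$. For each fixed $\alpha$ it maps into $L^2$. So there is a nonzero mode as soon as
\begin{equation}\label{disp}
2\alpha=J\big((I-\mathcal V\mathcal R)^{-1}\mathcal V\mathsf e\big).
\end{equation}

Take $\alpha=O(\ve^2)$. By dominated convergence, the right side of \eqref{disp} is $J(\mathcal Ve_2+\mathcal V\mathsf w_1)+o(\ve^2)$. Here $\mathsf w_1$ is the part of $\mathcal R\mathcal Ve_2$ with $\beta\neq0$. The third component of \eqref{mode} shows that its pressure satisfies $\Pi/(y-c)=O(\alpha^2\ve)$ in $L^2$. Up to this error, $(y-c)a_1+v_1=\langle\varphi_y\rangle-\varphi_y$. Also
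\[
\langle(\mathcal V\mathsf w_1)^1\rangle=-2\langle\varphi a_1\rangle-\partial_y\langle\varphi v_1\rangle .
\]
After an integration by parts, \eqref{disp} becomes
\[
\alpha=\int\frac{\psi(R,y)}{(y-c)^3}\,dy+o(\ve^2),\qquad\psi=\langle s^1\partial_ys^1\rangle-\langle s^1\rangle .
\]
The equation for $s^1$ gives
\[
(\partial_t-\nu\partial_y^2)\psi=-\nu\partial_y\langle|\nabla s^1|^2\rangle-\tfrac12\partial_y^2\langle s^2|s^1|^2\rangle .
\]
By \eqref{S}, the last term contributes $O(\ve^3)$. The contribution of $\psi(t_1)$ tends to zero as $R\to\infty$. Using \eqref{S} and \eqref{limit}, we arrive at
\[
\frac{\alpha}{\ve^2}=\Psi(c)+o(1),\qquad\Psi(c)=-3\int\frac{X(y)\,dy}{(y-c)^4},
\]
where
\[
X=\int_0^1e^{(1-\sigma)\partial_y^2}\langle|\nabla\Sigma(\sigma)|^2\rangle\,d\sigma .
\]
The error is analytic in $c$. It is small when $\ve$ is small and $R\ge R(\ve)$.

The function $X$ is positive and integrable. So $\Psi(c)\sim-3\|X\|_{L^1}c^{-4}$ as $c\to\infty$ in the sector $\pi/8\le\arg c\le3\pi/8$. Hence $\Psi(c_0)>0$ at some point $c_0$ of this sector. Take $N$ large and $\ve=(N\Psi(c_0))^{-1/2}$. Rouch\'e's theorem gives a root of \eqref{disp} near $c_0$. After rescaling, the wave number is $1$ and the phase speed is $c/N$.
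\end{proof}

\section{Nonlinear Stability Below the Threshold}

\begin{theorem}\label{stable}
There is $C>0$ such that the following holds for large $R$. Suppose that either
\begin{enumerate}
\item[(a)] $\|u_0\|_{L^2}\le R^{-5/4}(\log R)^{-C}$, or
\item[(b)] $\|u_0\|_{L^2}+\|\nabla_{x,z}u_0\|_{L^2}\le R^{-7/6}(\log R)^{-C}$.
\end{enumerate}
Then every solution with datum $u_0$ is smooth for $t>1$. It satisfies $\|u(t)\|_{L^2}\le R^{-1/6}$ for all $t$, and $\|u(t)\|_{L^\infty}\to0$ as $t\to\infty$.
\end{theorem}

Let $\theta=1$ in case (a), and $\theta=2/3$ in case (b). The size of the datum is then at most $\delta=\nu^{1+\theta/4}L^{-C}$. To each frequency we attach three scales,
\[
\kappa=\max(|p|,T,T|\alpha|^{1/3}),\qquad A=\min(\nu\kappa^3,\kappa),\qquad B=\max(|\beta|,A).
\]
They satisfy $\max(1,|\alpha|)\le A\le B\le\kappa$. A \emph{block} is a set of frequencies on which $\kappa$ and $B$ lie in given dyadic intervals. Put
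\[
|f|_\flat=\frac AB|f^1|+|f^\perp|,\qquad
w=(1+\sqrt\nu\kappa)\big[(1+|\alpha|)(1+|\beta|)\big]^{(1-\theta)/2}e^{\mathbf 1_{\alpha\ne0}t/T}.
\]
For a solution of the linear system \eqref{NS} on $[t_0,t_1]$, where $t_0\in[0,1]$, let
\[
\M[u]=\big\|w|\hat u(t_0)|_\flat\big\|_{L^2}+\int_{t_0}^{t_1}\big\|w|\hat f|_\flat\big\|_{L^2}\,dt .
\]

\begin{lemma}\label{blocks}
On each block,
\begin{align}
\big\|w(A|\hat u^1|+B|\hat u^\perp|)\big\|_{L^r_tL^2}&\la\kappa\,(\nu\kappa^2)^{-1/r}\M[u],&&1\le r\le\infty,\label{b1}\\
\|w\hat u^2\|_{L^r_t\ell^2_{\alpha,\beta}L^1_\eta}&\la\kappa^{1/2}(\nu\kappa^2)^{-1/r}\M[u],&&r=1,2.\label{b2}
\end{align}
\end{lemma}

\begin{proof}
By Minkowski's inequality, it suffices to propagate a force $f$ from a single time $t'$. Let $\sigma=\nu(t-t')\max(\kappa,\kappa')^2$ and $H=T|\alpha|^{1/3}$. Use \eqref{enh} when $\alpha\neq0$, and $t\le TL^2$ when $\alpha=0$. The viscous factor times $e^{\mathbf 1_{\alpha\ne0}(t-t')/T}$ is then $O(e^{-\sigma/(CL^2)})$. So we may ignore powers of $1+\sigma$ in the inviscid propagator. Since $|\eta-\eta'|\le\sigma H$, the scales at $t'$ and at $t$ are then comparable.

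Suppose $\kappa\le4(1+\sigma)H$. Then $A$ and $\nu\kappa^3$ are comparable to $|\alpha|$, and $B$ is comparable to $k$. We have $|\zeta[f]|\lesssim k\kappa|f|_\flat$. So \eqref{kelvin} and \eqref{recon} give
\[
|\alpha||u^1|+k|u^\perp|\lesssim\kappa|f|_\flat,\qquad|u^2|\lesssim\kappa kK^{-2}|f|_\flat .
\]

Otherwise $|p|$ stays comparable to its initial value, and $\int|\alpha|/|p|\lesssim1$. Now use the equation $\dot u=-u^2e_1+2\alpha u^2p/|p|^2$. Together with $A(t-t')\le\sigma\kappa$, it gives $|u^\perp|\lesssim|f|_\flat$ and $A|u^1|\lesssim\kappa|f|_\flat$.

These bounds imply \eqref{b1}. In the second case, \eqref{b2} follows from the Cauchy-Schwarz inequality in $\eta$. In the first case, Young's inequality gives
\[
\Big\|\int\frac{k\,|f(\xi)|_\flat}{k^2+(\xi-\alpha t)^2}\,d\xi\Big\|_{L^2_t}\le\pi|\alpha|^{-1/2}\big\||f|_\flat\big\|_{L^2_\xi},
\]
which proves \eqref{b2} for $r=2$. The case $r=1$ follows by using the exponential factor.
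\end{proof}

\begin{lemma}\label{bil2}
For divergence-free $u_1,u_2$, we have
\[
\M[\B(u_1,u_2)]\la\nu^{-1-\theta/4}\M[u_1]\M[u_2].
\]
\end{lemma}

\begin{proof}
Let $\M[u_j]=1$. Restrict $u_1$, $u_2$ and the output to blocks. The subscripts $\pm$ denote the larger and the smaller of the two input scales. The output has $\kappa\lesssim\kappa_+$ and $A\lesssim A_+$.

In each horizontal variable, apply the Cauchy-Schwarz inequality in the smallest of the three frequencies. With the weight $w$, the horizontal convolution then costs
\[
\mathsf b=\big(A_-\min(B,B_1,B_2)\big)^{\theta/2}.
\]
By \eqref{b1}, the amplitude of $u_2$ in the norm $|\cdot|_\flat$ of the output is
\[
G=\kappa_2\max\Big(\frac1{B_2},\frac A{BA_2}\Big),\qquad\text{and}\qquad
\mathsf bG\lesssim\frac{\kappa_2(A_1A_2)^{\theta/2}}{A_2}.
\]
Set aside the factors $1+\sqrt\nu\kappa$ for the moment. We claim that each term of $u_1\cdot\nabla u_2$ contributes $\la\mathcal C$, where
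\[
\mathcal C=\frac{\kappa_-^{3/2}(A_1A_2)^{\theta/2}}{\nu\kappa_+A_-}.
\]

For the horizontal derivatives, place the factor with the larger $\kappa$ in $L^1_tL^2$, and the other in $L^\infty_t\ell^2L^1_\eta$. This gives
\[
\frac{\kappa_-^{1/2}\kappa_1}{\nu\kappa_+^2}\Big(\frac{A_2}{A_1}+\frac{B_1+\min(B,B_2)}{B_1}\Big)\mathsf bG\lesssim\mathcal C .
\]
For the last term we used $\min(B,B_2)G\lesssim\kappa_2A_+/A_2$ and $\mathsf b/B_1\le(A_1A_2)^{\theta/2}/A_1$.

Now consider $u_1^2\partial_yu_2$. If $\kappa_2\ge\max(\kappa_1,\nu^{-1/2})$, then $A_2=\kappa_2$, and the bound for the $x$-derivative applies. Otherwise use \eqref{b2}, with $r=2$ if $\kappa_1\le\kappa_2$ and $r=1$ if not. The contribution is
\[
\frac{\kappa_2\,\mathsf bG}{\nu\kappa_1^{1/2}\kappa_+}\lesssim(\kappa_-/\kappa_+)^{1/2}\,\mathcal C .
\]
This proves the claim.

Since $\kappa_-^{3/2}A_-^{-1/2}\le\nu^{-1/2}(1+\sqrt\nu\kappa_-)$, restoring the weights leaves
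\[
\nu^{-3/2}A_+^{\theta/2}\kappa_+^{-1}\lesssim\nu^{-1-\theta/4}(1+\sqrt\nu\kappa_+)^{-1/2}.
\]
Here we used $2/3\le\theta\le1$. For a given $\kappa_+$ there are $O(\log^5\kappa_+)$ triples of blocks. So the sum over all blocks costs only a power of $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
In case (a), the energy inequality gives a time $t_0\le1$ at which $\|u\|_{L^2}+\sqrt\nu\|\nabla u\|_{L^2}\lesssim\delta$. In case (b) the same holds in $Y=H^1_{x,z}L^2_y$. Indeed,
\[
\int|\nabla_{x,z}u|^2|\nabla u|\le\|\nabla_{x,z}u\|_{L^\infty_yL^2}\|\nabla_{x,z}u\|_{L^2_yL^4}\|\nabla u\|_{L^2_yL^4}\lesssim\|u\|_Y\|\nabla u\|_Y^2 .
\]
Since $\delta\ll\nu$, the energy estimate in $Y$ closes on $[0,1]$. It gives a solution in $L^4_tL^6$, which is therefore the only one.

In both cases $\|w\hat u(t_0)\|_{L^2}\lesssim\delta$. Lemma \ref{bil2} and the contraction principle give a strong solution on $[t_0,t_1]$ with $\M[u]\lesssim\delta$. By weak-strong uniqueness, it is the given solution. The pointwise bounds in the proof of Lemma \ref{blocks} show that
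\[
\|\bar u^\perp\|_{L^2}\la\delta,\qquad\|\bar u^1\|_{L^2}+e^{t/T}\|u_{\neq}\|_{L^2}\la T\delta,\qquad\|u\|_{H^1}\le1 .
\]
By parabolic regularity, each higher norm is bounded by a power of $R$ for $t\geq2$. By interpolation, $u_{\neq}$ is $O(e^{-L^2/3})$ in each fixed Sobolev space on $[t_1/2,t_1]$.

On that interval, $\bar u^\perp$ therefore solves the 2D Navier-Stokes equations with a negligible force, and $\|\bar u^\perp\|_{L^2}\ll\nu$. The usual smoothing estimates for it, and for the scalar $\bar u^1$, give at time $t_1$
\[
\|(h\nabla)^j\bar u^\perp\|_{L^2}\la\delta,\qquad\|(h\nabla)^j\bar u^1\|_{L^2}\la T\delta\qquad(j\le41).
\]
So the two left sides in \eqref{hyp} are $\la h^{-3/2}\delta$ and $\la h^{-3/2}T\delta$. Since $h\ge\nu^{1/3}$ and $\delta\le\nu^{7/6}L^{-C}$, condition \eqref{hyp} holds when $C$ is large. Lemma \ref{streak} gives $\|u\|_{L^2}\la R\delta$ for all later times, together with the remaining assertions.
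\end{proof}

\begin{remark}
The size $R^{-5/4}$ is the $L^2$ norm of one eddy with diameter and velocity $R^{-1/2}$, which is just nonlinear. To prove $\gamma(L^2)=5/4$, one would have to follow a localized perturbation of about this size as it spreads over the whole domain.
\end{remark}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{streak}]
\emph{Step 1: the streak.} The norm $\|g\|_h$ controls $\hat g$ in $\ell^2_\beta L^1_\eta$, and $\|g\|_h'$ controls it in $\ell^1_\beta L^1_\eta$. Hence
\begin{gather*}
\|fg\|_h\lesssim\|f\|_h'\|g\|_h,\qquad\|fg\|_h'\lesssim\|f\|_h'\|g\|_h',\\
\|fg\|_h\lesssim h^{-1/2}\|f\|_h\|g\|_h .
\end{gather*}
For $t_1\le t'<t\le R$, $h_0=h(t')$ and $j=0,1$, we have
\[
\|\nabla^je^{\nu(t-t')\Delta}g\|_h\lesssim(h^2-h_0^2)^{-j/2}(h_0/h)^{1/2}\|g\|_{h_0}.
\]
Now $s^\perp$ solves the 2D Navier-Stokes equations, and
\[
(\partial_t-\nu\Delta)s^1=-s^2-s^\perp\cdot\nabla s^1,\qquad\nabla s^2=(-\partial_zs^3,\partial_zs^2).
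\]
Under \eqref{S}, $\|s^\perp\otimes s^\perp\|'_{h}\lesssim\ve^2\nu^2/h^2$ and $\|s^\perp\cdot\nabla s^1\|_h\lesssim\ve^2\nu$. Insert these bounds in Duhamel's formula, with $dt'=2h_0\,dh_0/\nu$. The linear terms obey \eqref{S}, and the quadratic terms obey it with $\ve^2$. A contraction proves the assertions about $s$ for $t\le R$.

Put $\mathbf s=(\nu s^1,s^2,s^3)$. Since $s^2$ has zero $z$-average, the lift-up term in the energy identity for $\mathbf s$ is at most $\frac\nu2\|\nabla\mathbf s\|_{L^2}^2$. So $\|\mathbf s\|_{L^2}$ is nonincreasing, which gives the $L^2$ bound for $s$. The same estimate in $H^{40}$, started at $t=R$, gives
\[
\sup_{t\ge R}\|\mathbf s\|_{H^{40}}^2+\nu\int_R^\infty\|\nabla\mathbf s\|_{H^{40}}^2\,dt\lesssim\ve^2\nu^2 .
\]
Thus \eqref{S} holds for all $t\ge t_1$, with one derivative less. In what follows, we let the number of derivatives in $\|\cdot\|_h$ drop as needed; twenty will remain.

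\emph{Step 2: linear stability of the streak.} Let $u$ now have zero $x$-average, and solve the equations linearized at $(U,s^\perp)$, where $U=y+s^1$. Fix $t_0\ge t_1$ and $h=h(t_0)$. We work on $t_0\le t\le t_0+h^2/\nu$. Note that $\nu/h^2\le1/T$.

Use the coordinates $(x,U,z)$, and put $J=U_y$. Introduce the covariant components and the flux,
\[
\fu=\big(u^1,\ u^2/J,\ u^3-U_zu^2/J\big),\qquad\fv=J^{-1}\big(u^1,\ u\cdot\nabla U,\ u^3\big).
\]
In the new coordinates $\nabla\cdot\fv=0$.

Let $G$ stand for any $x$-independent coefficient with
\[
\|G\|_h+(h^2/\nu)\|\partial_tG\|_h\lesssim\ve h .
\]
Matrices of this type will never couple the first component with the other two. By \eqref{S}, the equations for $s$ and the product rules, $\nabla s^1$ and $(h^2/\nu)\partial_zs^\perp$ are of this type. These bounds, and the corresponding ones for $s^\perp$, are preserved by the change of coordinates. In particular $F:=\fv-\fu=G\fv$.

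The operator $\mathcal L=\partial_t+U\partial_x+s^\perp\cdot\nabla-\nu\Delta$ annihilates $U$. So in the new coordinates
\[
\mathcal L=\mathcal D+s^3\partial_z+\nu G\nabla^2,\qquad\mathcal D=\partial_t+U\partial_x-\nu\Delta,
\]
with the flat Laplacian. Also $\mathcal L\partial_jU=-\partial_js^\perp\cdot\nabla U=\nu h^{-2}G$, where $\partial_j$ denotes an original derivative. The linearized equations therefore become
\begin{equation}\label{cov}
\mathcal D\fu+\fv^2e_1+\nabla P=f,
\end{equation}
where
\[
f=\nu\big(G\nabla^2+h^{-1}G\nabla+h^{-2}G\big)\fv+G\fv^2e_1-s^3\partial_z\fv-\fv^2(0,\partial_ys^\perp).
\]
Take Fourier transforms in the new coordinates. In place of \eqref{kelvin}, equation \eqref{cov} gives
\begin{align*}
\Big(\frac d{dt}+\nu K^2\Big)\zeta[\fu]&=\zeta[f]-\alpha(\alpha F^1+\beta F^3),\\
\Big(\frac d{dt}+\nu K^2\Big)\omega[\fu]&=-\beta\fv^2+\omega[f].
\end{align*}
Define
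\begin{gather*}
\Lambda=k+1/h,\qquad\tilde K=(\Lambda^2+\eta^2)^{1/2},\qquad r=\nu K^2+|\alpha|/\tilde K+1/T,\\
\mathsf W=e^{(t-t_0)/T}\Lambda^{-2}(\tilde K+\eta\sgn\alpha)^2,\qquad|f|_\circ=\frac{|\alpha|}k|f^1|+|f^\perp|,
\end{gather*}
and, for each label,
\[
\fm=\mathsf W|\fu|_\circ(t_0)+\sup_t\mathsf W|F|_\circ+\int\mathsf W\big(r|F|_\circ+|f|_\circ\big)dt .
\]

Along a path, the logarithmic derivative of $\mathsf W/\tilde K$ is at most $1/T-|\alpha|/\tilde K$. With \eqref{enh}, the first equation therefore gives
\[
\sup_t|\mathsf Z|+\int r|\mathsf Z|\,dt\lesssim\fm,\qquad\mathsf Z=\frac{\mathsf W\zeta[\fu]}{k\tilde K}.
\]
Since $K^2\fv^2=\zeta[\fu]+\zeta[F]$, we have
\[
\mathsf W|\alpha\fv^2|\lesssim\Lambda\Big(\frac{|\alpha|k}{K^2}+r\Big)|\mathsf Z|+\Lambda r\mathsf W|F|_\circ .
\]
Insert this in the second equation and use \eqref{recon} for $\fv$. We obtain
\begin{equation}\label{resp}
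k\sup_t\mathsf W|\fv|_\circ+\int\mathsf W\big(kr|\fv|_\circ+|\alpha\fv^2|\big)dt\lesssim\Lambda\fm .
\end{equation}

We now estimate $\fm$ in $\ell^2_\beta L^2_\xi$, for fixed $\alpha$. A shift of the frequency by $p_1=(0,\eta_1,\beta_1)$ changes $\mathsf W$, $r$ and $\Lambda$, together, by at most a factor $C(1+h|p_1|)^{12}$. Let $\tilde G=(1+h|p|)^{12}\sup_t|\hat G|$. The bound on $\partial_tG$ shows that $\tilde G$ is $O(\ve h)$ in $\ell^2L^1$ and $O(\ve)$ in $\ell^1L^1$. Since $\Lambda/k=1+1/(hk)$ and $1/k\in\ell^2_\beta$,
\[
\Big\|\tilde G*\Big(\frac\Lambda k\fm\Big)\Big\|_2+\Big\|\frac\Lambda k(\tilde G*\fm)\Big\|_2\lesssim\ve\|\fm\|_2 .
\]
We also have $\nu(K+1/h)^2\lesssim r$. So this inequality and \eqref{resp} handle $F$ and all the terms of $f$ that contain $G$. The first norm serves for the components $2$ and $3$, and the second for the component $1$.

The analogous majorants of $s^3$ and $\partial_ys^\perp$ are $O(\ve\nu/h)$ and $O(\ve\nu/h^2)$ in $\ell^1L^1$. For $s^3\partial_z\fv^\perp$, use $\nu\Lambda/h\lesssim r$. For the first component, do the same after writing $s^3\partial_z\fv^1=\partial_z(s^3\fv^1)-\fv^1\partial_zs^3$. For the last term of $f$, \eqref{resp} gives
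\[
\frac\nu{h^2}\int\mathsf W|\fv^2|\,dt\lesssim\frac{\nu\Lambda}{h^2}\min(1,T/k)\,\fm\lesssim\fm .
\]
Altogether $\|\fm\|_2\le\|\mathsf W|\fu|_\circ(t_0)\|_2+C\ve\|\fm\|_2$. For small $\ve$, we conclude that
\[
\|u(t)\|_{H^{-3}}\le R^Ce^{-(t-t_0)/T}\|u(t_0)\|_{H^2}.
\]

Parabolic smoothing over a time $R^{-C}$ restores the lost derivatives, at the cost of another power of $R$. Each of our intervals has length at least $TL^2$, so these powers are absorbed when the intervals are concatenated. The linearized propagator on fields with zero $x$-average thus satisfies, for $t>t'\ge t_1$,
\begin{equation}\label{prop}
\|\mathcal S(t,t')\|_{H^{2-j}\to H^2}\le R^C\big(1+(t-t')^{-j/2}\big)e^{-(t-t')/2T},\qquad j=0,1 .
\end{equation}

\emph{Step 3: the nonlinear problem.} Return to the solution $u$ of the lemma. Let $v=u-s$ and $\mathbf v=(\nu\bar v^1,\bar v^\perp)$, so that $\mathbf v(t_1)=0$.

In the energy identity for $\mathbf v$, the lift-up term is absorbed as in Step 1. The term $\int(\bar v^\perp\cdot\nabla\mathbf s)\cdot\mathbf v$ vanishes when $\mathbf v$ is independent of $z$. So it is bounded by
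\[
C\|\nabla\mathbf s\|_{L^\infty}\|\mathbf v\|_{L^2}\min\big(\|\mathbf v\|_{L^2},\|\nabla\mathbf v\|_{L^2}\big).
\]
By Step 1, $\|\nabla\mathbf s\|_{L^\infty}\lesssim\ve/t$ for $t\le R$, and $R\int_R^\infty\|\nabla\mathbf s\|_{L^\infty}^2dt\lesssim\ve^2$. As long as $\|v\|_{H^2}\le1$, Gronwall's inequality and parabolic smoothing give
\[
\|\bar v(t)\|_{H^2}\le R^C\Big(\int_{t_1}^t\|v_{\neq}\|_{H^2}^2dt'+\sup_{[t_1,t]}\|v_{\neq}\|_{H^2}^2\Big).
\]
On the other hand, $v_{\neq}$ solves the linearized equations with a force that is $O(\|v\|_{H^2}\|v_{\neq}\|_{H^2})$ in $H^1$. Its initial size, $e^{-L^2/4}$, is smaller than every power of $1/R$. So \eqref{prop} and a continuity argument give, for all $t\ge t_1$,
\[
\|\bar v\|_{H^2}+e^{(t-t_1)/4T}\|v_{\neq}\|_{H^2}\le e^{-L^2/8}.
\]
In particular, the solution is global and smooth. The energy inequalities also give $\int^\infty\|\nabla\bar u\|_{L^2}^2dt<\infty$. Together with the uniform Sobolev bounds, this implies $\|u(t)\|_{L^\infty}\to0$.
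\end{proof}

\end{document}
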